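\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\las}{\mathrm{las}}
\newcommand{\vol}{\operatorname{vol}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[The third level of the Lasserre hierarchy]{The third level of the Lasserre hierarchy is exponentially stronger than the linear programming bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the third level of the Lasserre hierarchy improves on the linear programming bound by a factor exponential in the dimension, for sphere packing and for spherical codes with a small fixed angle. It also improves exponentially on all $k$-point bounds, even when $k$ grows subexponentially. The proof shows that near-optimal solutions of the linear program must oscillate at prescribed frequencies, and that the positivity conditions on five points rule this out.
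\end{abstract}

\subjclass[2020]{90C22, 52C17}
\maketitle
\tableofcontents

\section{Introduction}

The main source of upper bounds for packing problems in high dimensions is linear programming: the bound of Delsarte, Goethals, and Seidel \cite{DGS} for spherical codes, and that of Cohn and Elkies \cite{CE} for sphere packings. In 1978 Kabatiansky and Levenshtein \cite{KL} used the former to bound the packing density in $\R^n$ by $2^{-(0.5990\ldots+o(1))n}$. The limit of the method is now known. Confirming a conjecture from \cite{ACHLT}, it was shown in \cite{OAI} that the Cohn--Elkies bound equals
\begin{equation}\label{eq:LP}
\big(\sqrt{e/(2\pi)}+o(1)\big)^n=2^{-(0.6044\ldots+o(1))n}.
\end{equation}
For the corresponding question for codes see Salmon \cite{Sal1,Sal2}.

Semidefinite programming bounds were developed to go further. They include the three-point bounds \cite{Sch,BV,CLS}, the $k$-point bounds \cite{LMOV}, and the Lasserre hierarchy \cite{Las}, adapted to packing problems by de Laat and Vallentin \cite{LV}. In many fixed dimensions these are strictly better than linear programming; see, e.g., \cite{Li,LLM}. De Laat, Machado, and de Muinck Keizer \cite{LMM} pointed out that they had produced nothing new as $n\to\infty$. They then obtained a first asymptotic result, for equiangular lines, where they found the second and third levels to be far stronger than the $k$-point bounds. For packings and codes, to our knowledge, no fixed level of a semidefinite hierarchy has been shown to improve the exponent; see also \cite{CJJ} for binary codes.

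In this paper we show that the third level does. Let $V\subseteq\R^n$ be compact, let $B_r$ be the ball of radius $r$, and let $\las_t(V,r)$ be the $t$-th level of the hierarchy for the maximum size of a subset of $V$ with pairwise distances at least $2r$. The definition is recalled below.

\begin{theorem}\label{thm:main}
There are absolute constants $c>0$ and $n_0$ such that for all $n\geq n_0$, all compact $V\subseteq\R^n$, and all $r>0$,
\[
\las_3(V,r)\leq e^{-cn}\Big(\frac{e}{2\pi}\Big)^{n/2}\,\frac{\vol(V+B_{2\pi r})}{\vol(B_r)}.
\]
\end{theorem}

The $t$-th level for sphere packing is the limit of $\las_t([0,1]^n,r)\vol(B_r)$ as $r\to0$, and for $t=1$ this is the Cohn--Elkies bound \cite{CS}. So the third level, and with it the packing density, is exponentially smaller than \eqref{eq:LP}.

Taking more points into account is not by itself enough for such a gain. Let $\Delta_k$ denote the $k$-point bound, so that $\las_1=\Delta_2\geq\Delta_3\geq\cdots$.

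\begin{theorem}\label{thm:kpoint}
If $2\leq k\leq e^{o(n)}$, then uniformly in $V$ and $r$,
\[
\Delta_k(V,r)\geq e^{-o(n)}\Big(\frac{e}{2\pi}\Big)^{n/2}\,\frac{\vol(V)}{\vol(B_r)}.
\]
\end{theorem}

Together the theorems give the following for spherical codes with minimal angle $\theta$, where $\las_1$ is the Delsarte--Goethals--Seidel bound.

\begin{corollary}\label{cor:codes}
There is a $\theta_0>0$ such that for fixed $\theta\in(0,\theta_0]$, $r=\sin(\theta/2)$, $2\leq k\leq e^{o(n)}$, and all large $n$,
\[
\las_3(S^{n-1},r)\leq e^{-cn/2}\Delta_k(S^{n-1},r)\leq e^{-cn/2}\las_1(S^{n-1},r).
\]
\end{corollary}

We argue by contradiction and do not compute $c$ or $\theta_0$; the values implicit in the proof are extremely small. We do not know whether the second level suffices, or whether the corollary holds for all $\theta<\pi/2$.

We use the formulation of the hierarchy by measures. Let $\mathcal I_m$ be the space of subsets of $V$ with at most $m$ elements and pairwise distances at least $2r$. Given a finite nonnegative measure $\lambda$ on $\mathcal I_m$ with $\lambda(\{\emptyset\})=1$ and a continuous function $f$ of $j\leq m$ points, write
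\begin{equation}\label{eq:E}
\E\sum_{x_1,\dots,x_j}f(x_1,\dots,x_j)=\int\sum_{\{x_1,\dots,x_j\}=S}f(x_1,\dots,x_j)\,d\lambda(S).
\end{equation}
Repeated entries are allowed. If $\lambda$ counts the subsets of a packing $X$, this is the sum of $f$ over $X^j$. A \emph{polynomial} of degree at most $t$ is a linear combination of formal sums $\sum f$ with $j\leq t$; these are multiplied like ordinary sums. Then $\las_t(V,r)$ is the supremum of $\E\sum_x1$ over all such $\lambda$ on $\mathcal I_{2t}$ with
\[
\E|G|^2\geq0\quad\text{for all polynomials $G$ of degree at most $t$}.
\]
By the strong duality theorem of \cite{LV}, this equals the value of the minimization problem over positive kernels used in \cite{LMM}. For $\Delta_k(V,r)$ we take $\lambda$ on $\mathcal I_k$ and instead require
\begin{equation}\label{eq:kpoint}
\E\sum_{u_1,\dots,u_j}|G_u|^2\geq0\qquad(0\leq j\leq k-2)
\end{equation}
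for all polynomials $G_u$ of degree at most $1$ depending continuously on $u=(u_1,\dots,u_j)$. These are the positivity conditions of \cite{LMOV}.

A feasible $\lambda$ need not come from packings; $\E$ is only a pseudo-expectation in the sense of \cite{BBH}. We therefore cannot pass to subsets, delete exceptional points, or use the pigeonhole principle. Scale so that the minimal distance is $\sqrt n/\pi$, which makes \eqref{eq:LP} correspond to one point per unit volume. We show that at this density the phase $e^{-\pi i\xi|p-q|^2}$ shows no exponential cancellation on pairs at a suitable distance, both for $\xi$ tending to $1$ and for $\xi$ near $\tanh(\pi/2)$. The same holds after weighting the points by polynomials. Using the first frequency twice, we build a weight under which the points behave like an even unimodular lattice. Such a lattice does show cancellation at the second frequency, and regrouping the five points involved turns this into a contradiction.

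Several ingredients come from earlier work. Our auxiliary functions are a variant of the saddle point construction in \cite{OAI}, written as integrals of complex Gaussians in the manner of \cite{Via}. Proposition~\ref{prop:LP} and Lemma~\ref{lem:mass} are in essence the two halves of \eqref{eq:LP}, and we prove them in the forms we need. That a biased bilinear phase signals dual structure is the theme of \cite{BZ}. The measure used for Theorem~\ref{thm:kpoint} is Kirkwood's superposition approximation, and it is analogous to the construction in \cite{FK} for random graphs.

Section~\ref{sec:aux} constructs the auxiliary functions, and Section~\ref{sec:osc} derives the forced oscillation from them. Section~\ref{sec:four} contains the inequalities valid at the second level. Theorem~\ref{thm:main} is proved in Section~\ref{sec:third}, and the remaining statements in Section~\ref{sec:kpoint}.

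\section{Auxiliary functions from complex Gaussians}\label{sec:aux}

From now on $n$ tends to infinity through some infinite set, and $A\lesssim B$ means $A\leq e^{o(n)}B$, uniformly in all free variables. We use $\hat f(w)=\int f(v)e^{-2\pi iv\cdot w}\,dv$. For $\zeta=y+i\xi$ with $y>0$, put
\[
\gamma_\zeta(v)=y^{n/2}e^{-\pi\zeta|v|^2},\qquad\text{so that}\qquad\hat\gamma_\zeta(w)=(y/\zeta)^{n/2}e^{-\pi|w|^2/\zeta}.
\]
Thus $|\gamma_\zeta|=\gamma_y$ is a probability density. We write radial functions on $\R^n$ as functions of $s=2\pi|v|^2/n$. The distance $\sqrt n/\pi$ corresponds to $s=2/\pi$.

On the strip $\mathcal S=\{z=x+i\tau:0\leq x\leq1\}$ define
\[
Z(z)=\frac{z\cot(\pi z/2)}{1-z},\qquad Q(z)=\frac{z}{Z(z)},\qquad W(z)=\frac12\int_0^zQZ'.
\]
These functions are holomorphic for $-1<x<2$. As $|\tau|\to\infty$ we have $Z=O(1)$, $Z'=O(\tau^{-2})$, $|Q|\sim|\tau|$, and $W=O(\log|\tau|)$. Moreover,
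\begin{equation}\label{eq:Z}
Z(1-z)=\frac1{Z(z)},\qquad Z(1+i\tau)=(1+i\tau)Y(\tau),\qquad Y(\tau)=\frac{\tanh(\pi\tau/2)}{\tau}.
\end{equation}
The function $Y$ decreases from $\pi/2$ to $0$ on $[0,\infty)$, and $1/Y\leq1+|\tau|$. By the maximum principle $\Re Z>0$ on $\mathcal S$. Differentiating, and evaluating at $z=1/2$ and then at $z=1$, gives
\begin{equation}\label{eq:W}
W(z)-\tfrac12\log Z(z)=W(1-z),\qquad\Re W(1+i\tau)=\tfrac12\log Y(\tau).
\end{equation}

\begin{lemma}\label{lem:D0}
We have $Z'>0$ on $[0,1]$, $Q'>0$ on $[0,1)$, and $\Re Q(z)\geq Q(x)$ on $\mathcal S$. The function
\[
D_0(z)=\frac1{2\tau}\Im\big((Q(z)-Q(x))Z'(z)\big),
\]
extended continuously to $\tau=0$, is positive on $\mathcal S\setminus\{1\}$.
\end{lemma}

\begin{proof}
By symmetry we may take $\tau\geq 0$. The expansion
\[
Q(z)=\frac2\pi+\frac2\pi\sum_{m\geq1}\Big(2-\frac{2m}{2m-1+z}-\frac{2m}{2m+1-z}\Big)
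\]
shows that $Q'>0$ on $[0,1)$, and that $\Re Q(z)>Q(x)$ and $\Im Q(z)\geq0$ for $\tau>0$. It remains to prove that $\Re Z'>0$ on $\mathcal S$ and that $\Im Z'>0$ for $\tau>0$. Since $Z'$ is bounded, and real on $[0,1]$, it suffices to check this on the lines $x=0$ and $x=1$.

We have $\Re Z'=\partial_\tau\Im Z$, $\Im Z'=-\partial_\tau\Re Z$, $Z'(0)=2/\pi$, and $Z'(1)=\pi/2$. For $\tau>0$ let $\varsigma=\pi\tau/\sinh(\pi\tau)$. Then $\tau Y'/Y=\varsigma-1<0$, which with \eqref{eq:Z} settles the line $x=1$. On the line $x=0$ we have $Z=(1+i\tau)/((1+\tau^2)Y)$, so
\[
\tau\,\partial_\tau\log\Re Z=\frac{1-\tau^2}{1+\tau^2}-\varsigma,\qquad\tau\,\partial_\tau\log\Im Z=\frac{2}{1+\tau^2}-\varsigma.
\]
These have the required signs, because $(1+\tau^2)\varsigma=\prod_{m\geq2}(1+\tau^2/m^2)^{-1}$ lies strictly between $1-\tau^2$ and $1$.
\end{proof}

A \emph{perturbation} is a function $P(z)=z(z-1)+R(z)$ with $P'(0)\leq0$ and $0<P'(1)\leq1$, where $R$ is bounded and holomorphic on a strip wider than $\mathcal S$, real on the real axis, and purely imaginary on the line $x=1$. Thus $\Re P(1+i\tau)=-\tau^2$. For a perturbation $P$ and $\epsilon>0$, both independent of $n$, put
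\begin{gather*}
H_s(z)=W(z)+\epsilon P(z)-\tfrac12sZ(z),\\
f(s)=\int_\R e^{nH_s(x+i\tau)}\,d\tau,\qquad F(s)=\int_0^1\ell^{n/2}f(\ell s)\,d\ell.
\end{gather*}
The function $f$ is real and does not depend on $x\in[0,1]$. Taking $x=1$ and using \eqref{eq:W} shows $\|f\|_{L^1(\R^n)}\leq\int e^{-n\epsilon\tau^2}d\tau$. Taking the Fourier transform of each Gaussian and substituting $1-z$ for $z$, we get
\begin{equation}\label{eq:FT}
\hat f(s)=\int_\R e^{n(W(z)+\epsilon P(1-z)-sZ(z)/2)}\,d\tau,\qquad\hat F(s)=\int_0^1\hat f(s/\ell)\,d\ell,
\end{equation}
again along any vertical line in $\mathcal S$. In particular $|\hat F(0)|\leq\|f\|_1\lesssim1$.

\begin{lemma}\label{lem:aux}
Let $\epsilon$ be sufficiently small in terms of $P$, and put $s_1=\frac2\pi(1+2\epsilon P'(1))$. There are a constant $\kappa>0$ and positive decreasing functions $E=E_n$ on $[0,\infty)$ such that:
\begin{enumerate}
\item $|f|\lesssim E\lesssim F$ on $[0,\infty)$, and $E\lesssim e^{-\kappa n}F$ on $[s_1,\infty)$;
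\item $E(s)=e^{nH_{s_1}(1)}(s_1/s)^{n/2+1}$ for $s\geq s_1$;
\item if $P'(0)=0$, then $E(s)\geq e^{n\epsilon P(0)-ns}$ for $n\geq 8$.
\end{enumerate}
\end{lemma}

\begin{proof}
A point $x\in[0,1]$ is critical for $H_s$ when $s=s(x):=Q(x)+2\epsilon P'(x)/Z'(x)$. For this $s$,
\[
\partial_\tau\Re H_s(x+i\tau)=-\tau(D_0+\epsilon D_1),\qquad D_1(z)=\frac1\tau\Im\Big(P'(z)-P'(x)\frac{Z'(z)}{Z'(x)}\Big).
\]
The function $D_1$ is continuous on $\mathcal S$ and tends to $2$ as $|\tau|\to\infty$. Since $P''(1)=2$ and $Z''(1)/Z'(1)=\pi^2/6$, we have $D_1(1)\geq2-\pi^2/6>1/3$. Hence $\{D_1\leq1/3\}$ is compact and avoids $1$. By Lemma~\ref{lem:D0}, $D_0+\epsilon D_1\geq\epsilon/3$ on $\mathcal S$ for small $\epsilon$. So for $s=s(x)$,
\begin{equation}\label{eq:saddle}
H_s''(x)\geq\epsilon/3,\qquad\Re H_s(x+i\tau)\leq H_s(x)-\epsilon\tau^2/6.
\end{equation}
Differentiating $H'_{s(x)}(x)=0$ shows that $s'(x)>0$. Also $s(0)\leq0$ and $s(1)=s_1$. Thus $\phi(s(x))=H_{s(x)}(x)$ defines a function $\phi$ on $[0,s_1]$, with $\phi'=-Z(x)/2\in[-\pi/4,0)$. By \eqref{eq:saddle} and Laplace's method,
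\[
f(s)=(1+o(1))\sqrt{2\pi/(nH_s''(x))}\,e^{n\phi(s)}
\]
uniformly on $[0,s_1]$. Put $E=e^{n\phi}$ on this interval, and define $E$ by (2) beyond it. Then $E$ decreases, and (1) holds on $[0,s_1]$. For $n\geq8$ we have $(\log E)'\geq-n$. If $P'(0)=0$, then $\phi(0)=\epsilon P(0)$, which gives (3).

Now let $s\geq s_1$ and consider
\[
A(s,\tau)=\Re H_s(1+i\tau)+\tfrac12\log s=\tfrac12\big(\log(sY(\tau))-sY(\tau)\big)-\epsilon\tau^2.
\]
We claim that $A(s,\tau)\leq A(s_1,0)$. If $sY(\tau)\geq s_1Y(0)$, this holds because $s_1Y(0)>1$. Otherwise $sY(\tau)=s_1Y(\tau')$ for some $|\tau'|\leq|\tau|$, and $A(s,\tau)\leq A(s_1,\tau')\leq A(s_1,0)$ by \eqref{eq:saddle}. Since $\int e^{A(s,\tau)}d\tau=O(s^{-2})$, we obtain
\begin{equation}\label{eq:tail}
s^{n/2}|f(s)|\lesssim s^{-2}s_1^{n/2}E(s_1),
\end{equation}
and so $|f|\lesssim E$. Finally, $s^{n/2+1}F(s)=\int_0^su^{n/2}f(u)\,du$. The function $\phi(u)+\frac12\log u$ has derivative $1/(2s_1)-\pi/4<0$ at $s_1$. Hence for some $\kappa>0$ and large $n$, the integral over $[0,s_1]$ is at least $e^{\kappa n}s_1^{n/2}E(s_1)$. By \eqref{eq:tail} the rest of the integral is exponentially smaller in absolute value, which completes (1).
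\end{proof}

\section{Oscillation of near-optimal pair distributions}\label{sec:osc}

Call a compactly supported complex measure $\sigma$ on $\R^n$ \emph{admissible} if $\hat\sigma\geq0$ and $\sigma$ is supported on $\{0\}\cup\{|v|\geq\sqrt n/\pi\}$. We write $\sigma(0)$ for its mass at the origin. The first result is a local form of the linear programming bound.

\begin{proposition}\label{prop:LP}
If $\nu$ is admissible and nonnegative, then $\int_{v\neq0}\gamma_y\,d\nu\lesssim\nu(0)$ for all $y>0$. If $y\geq\pi/2+\delta$ for a fixed $\delta>0$, the right hand side may be multiplied by an exponentially small factor. In particular,
\begin{equation}\label{eq:local}
\int\gamma_y\,d\nu\lesssim\max(1,y^{n/2})\,\nu(0).
\end{equation}
\end{proposition}

\begin{proof}
Take $P=z(z-1)$, so that $\hat f=f$ and $s_1=2\mu/\pi$ with $\mu=1+2\epsilon$. Since $E$ decreases, \eqref{eq:FT} gives $|\hat F|\lesssim E\lesssim F$. Using first $\hat\nu\geq0$ with Parseval's identity, and then $\nu\geq0$, we find
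\[
\int F(\mu s)\,d\nu\lesssim\int\hat F(\mu s)\,d\nu\lesssim\nu(0)+e^{-\kappa n}\int F(\mu s)\,d\nu.
\]
Hence $\int E(\mu s)\,d\nu\lesssim\nu(0)$. For $s\geq2/\pi$ we have $E(\mu s)=\frac2{\pi s}e^{-\epsilon n}(es)^{-n/2}$. As $\epsilon$ can be arbitrarily small,
\[
\int_{v\neq0}s^{-1}(es)^{-n/2}\,d\nu\lesssim\nu(0).
\]
For $y\geq1$ the claim now follows from $\gamma_y=(es)^{-n/2}(yse^{1-ys})^{n/2}\leq2s^{-1}(es)^{-n/2}$. For $y\leq1$ it follows because $\int\gamma_y\,d\nu=\int\hat\gamma_y\hat\nu$ increases with $y$. If $u=2y/\pi\geq1$, then $\gamma_y\leq(ue^{1-u})^{n/2}\gamma_{\pi/2}$ for $s\geq2/\pi$, which gives the exponentially small factor.
\end{proof}

We now show that near equality in \eqref{eq:local} forces oscillation along the curve $Z(1+i\tau)$. It is essential for us that $\sigma$ need not be nonnegative. We set $Z(1+i\infty)=i$.

\begin{proposition}\label{prop:osc}
Let $\sigma$ and $\nu$ be admissible, with $|\sigma|\leq\nu$, $\nu(0)\lesssim1$, and $\int\gamma_{1/2}\,d\sigma\gtrsim1$. For every $\tau_0\in[1,\infty]$ there are $\zeta=\zeta(n)\to Z(1+i\tau_0)$ with $\Re\zeta>0$ and $|\int\gamma_\zeta\,d\sigma|\gtrsim1$.
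\end{proposition}

\begin{proof}
Let $\Theta(\zeta)=\int_{v\neq0}\gamma_\zeta\,d\sigma$. By Proposition~\ref{prop:LP} we have $|\Theta|\lesssim1$. Since $\hat\sigma$ is real, $|\Theta(\bar\zeta)|=|\Theta(\zeta)|$.

Fix a finite $\tau_0\geq1$ and $\delta\in(0,1/2)$. For $\omega<\pi$ close to $\pi$, take
\[
R(z)=K\,\frac{\sin\omega(1-z)}{C+\cos\omega(1-z)},\qquad C=\cosh(\pi\tau_0),
\]
with $K$ chosen so that $P'(0)=0$. As $\omega\to\pi$ we have $K\to(C-1)/\pi$ and $P'(1)\to2/(C+1)$. So $P$ is a perturbation, and $P(0)>0$. The even function
\[
\Re R(i\tau)=\frac{K\sin\omega}2\sum_\pm\frac1{\cos\omega+\cosh(\omega\tau\pm\pi\tau_0)}
\]
and its first two derivatives tend to $0$ as $\omega\to\pi$, uniformly outside the set $J=\{\tau:||\tau|-\tau_0|<\delta\}$. We fix $\omega$ such that
\begin{equation}\label{eq:bump}
\Re P(i\tau)\leq P(0)-\tau^2/2\qquad(\tau\notin J).
\end{equation}
Next choose $\epsilon$ as in Lemma~\ref{lem:aux} with $\epsilon\max_\tau\Re P(i\tau)\leq\delta/4$. Then choose $\mu\in(1,1+\delta)$ with $\frac12\log\mu<\epsilon P(0)$.

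By Lemma~\ref{lem:aux}, $\hat\gamma_{1/2}=e^{-ns}\lesssim e^{-n\epsilon P(0)}F(s/\mu)$. We integrate this against $\hat\sigma\geq0$. The Fourier transform of $F(s/\mu)$ is $\mu^{n/2}\hat F(\mu s)$, which we expand by \eqref{eq:FT} along the line $x=1$. With \eqref{eq:W} this gives
\[
1\lesssim\mu^{n/2}e^{-n\epsilon P(0)}+\int_0^1\!\!\int_\R\ell^{n/2}e^{n\epsilon(\Re P(i\tau)-P(0))}\,\Big|\Theta\Big(\frac\mu\ell Z(1+i\tau)\Big)\Big|\,d\tau\,d\ell.
\]
The first term, which comes from the origin, is exponentially small. So is the part of the integral with $\tau\notin J$. Indeed, in a small fixed neighborhood of $\tau=0$ we have $\mu Y(\tau)/\ell\geq\sqrt\mu\,\pi/2$, so that $\Theta$ is exponentially small, and outside it we use \eqref{eq:bump}. The part with $\tau\in J$ and $\ell\leq1-\delta$ is $\lesssim e^{-\delta n/4}$. Hence for all large $n$ there are $\tau\in J$ and $\ell\in[1-\delta,1]$ with
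\[
|\Theta(\mu Z(1+i\tau)/\ell)|\geq e^{-\delta n},
\]
and we may take $\tau>0$.

Now let $\delta\to0$ sufficiently slowly with $n$. For the point $i$, let also $\tau_0\to\infty$ slowly. This gives the required $\zeta$ with $|\Theta(\zeta)|\gtrsim1$. Since $Y(1)<1$, the origin contributes an exponentially small amount to $\int\gamma_\zeta\,d\sigma$.
\end{proof}

\section{Inequalities at the second level}\label{sec:four}

A \emph{pseudo-packing of level $t$} is a family of finite, nonnegative, symmetric, compactly supported measures $m_j$ on $(\R^n)^j$, $0\leq j\leq2t$, with $m_0=1$ and the following properties. Here $\E\sum f$ stands for $\int f\,dm_j$.
\begin{enumerate}
\item[(a)] Any two entries of a tuple in the support of $m_j$ are equal or at distance at least $\sqrt n/\pi$.
\item[(b)] For $j\geq2$, the restriction of $m_j$ to $\{x_{j-1}=x_j\}$ is $m_{j-1}$.
\item[(c)] $\E|G|^2\geq0$ for all polynomials $G$ of degree at most $t$.
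\end{enumerate}
By \eqref{eq:E}, each feasible measure for $\las_t(V,\sqrt n/(2\pi))$ gives a pseudo-packing of level $t$. Property (c) implies the Cauchy--Schwarz inequality for polynomials of degree at most $t$.

Fix an even continuous $\psi\geq0$ with $\int\psi^2=1$ and with support so small that $\chi=\psi*\psi$ vanishes for $|v|\geq\sqrt n/\pi$. By (a) and (b), inserting the positive definite factor $\chi(u-u')$ in a sum has the effect of setting $u=u'$.

In the rest of this section $\E$ has level $2$. Let $K$ be a continuous positive semidefinite kernel on $\R^{2n}$. Then $\E\sum K\geq0$ by (c) and Mercer's theorem. Applying this to $K e^{-2\pi iw\cdot(p-q)}$ shows that
\begin{equation}\label{eq:pair}
\int h\,d\sigma=\E\sum_{p,x,q,x'}K\big((p,x),(q,x')\big)\,h(p-q)
\end{equation}
defines an admissible measure. It is nonnegative if $K\geq0$, and $\sigma(0)$ is obtained by setting $p=q$.

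A \emph{weight} is an expression $a(p)=f(p)$ or $a(p)=\sum_xf(p,x)$ with $f$ continuous. Let $a^+$ be the weight obtained by replacing $f$ with $|f|$. As in \eqref{eq:pair}, the formula $\int h\,d\sigma_a=\E\sum_{p,q}a(p)\overline{a(q)}h(p-q)$ defines an admissible measure, and $|\sigma_a|\leq\sigma_{a^+}$. We write $g_\beta=\gamma_\beta^{1/2}$, so that $\|g_\beta\|_2=1$ and $\hat g_\beta=g_{4/\beta}$.

\begin{lemma}\label{lem:mean}
If $\beta=\beta(n)\to0$, then for every weight $a$ and $w\in\R^n$,
\[
\E\Big|\sum_pg_\beta(p-w)a(p)\Big|^2\lesssim\int\gamma_{1/2}\,d\sigma_a.
\]
\end{lemma}

\begin{proof}
Let $C=\int\hat g_\beta^2/\hat\gamma_{1/2}=(1-\beta/2)^{-n/2}\lesssim1$. By the Cauchy--Schwarz inequality in Fourier space, the kernel $C\gamma_{1/2}(p-q)-g_\beta(p-w)g_\beta(q-w)$ is positive semidefinite. Multiply it by $a(p)\overline{a(q)}$ and apply $\E\sum$.
\end{proof}

A \emph{Gaussian with matrix $M$} is a positive multiple of
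\[
\exp\Big(-\pi\sum_{i,i'=1}^jM_{ii'}(x_i-v_i)\cdot(x_{i'}-v_{i'})\Big),
\]
where $M$ is real and positive definite and $v_1,\dots,v_j\in\R^n$. If $\Gamma$ is such a function and $M\preceq\operatorname{diag}(\beta_1,\dots,\beta_j)$, then comparing covariances gives a nonnegative measure $\Omega$ of total mass $\int\Gamma$ with
\begin{equation}\label{eq:mixture}
\Gamma(x_1,\dots,x_j)=\int\prod_{i=1}^j\gamma_{\beta_i}(x_i-w_i)\,d\Omega(w_1,\dots,w_j).
\end{equation}

\begin{lemma}\label{lem:wide}
If $\Gamma$ is a Gaussian in at most four points whose matrix tends to $0$, then $\E\sum\Gamma\lesssim\int\Gamma$.
\end{lemma}

\begin{proof}
Let $\beta\to0$ and $G=\sum_x\gamma_\beta(x-w)$. Lemma~\ref{lem:mean} and \eqref{eq:local}, applied to the nonnegative weight $a(p)=g_\beta(p-w)G$, give
\[
\E G^4\lesssim\sigma_a(0)=\E G^3\leq(\E G^4)^{1/2}(\E G^2)^{1/2}\leq(\E G^4)^{3/4}.
\]
So $\E G^4\lesssim1$. Suppose each of $G_1,\dots,G_4$ is of this form or equal to $1$. Then two rounds of Cauchy--Schwarz give $\E G_1G_2G_3G_4\leq\prod_i(\E G_i^4)^{1/4}\lesssim1$. Now use \eqref{eq:mixture}.
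\end{proof}

The next proposition supplies the exponential gain. It says that the bilinear phase below, which includes the factor $e^{2\pi i\xi_1p\cdot q}$, cannot undo the cancellation in $\gamma_\eta(p-q)$. This depends on the frequency $1$ being critical for density $1$.

\begin{proposition}\label{prop:cycle}
Suppose $\alpha,\beta\to0^+$, $\alpha/\beta\to0$, $\xi_0,\xi_1\to1$, and $0<|\eta|^2\leq\Re\eta$. Let $w_1,\dots,w_4\in\R^n$, and let $f_1,f_2$ be continuous with
\[
|f_1(p,u)|\leq g_\beta(p-w_1)\gamma_\alpha(u-w_3),\qquad|f_2(q,x)|\leq g_\beta(q-w_2)\gamma_\alpha(x-w_4).
\]
Then
\[
\Big|\E\sum_{p,u,q,x}f_1(p,u)f_2(q,x)\,\gamma_\eta(p-q)\,e^{2\pi i(\xi_1p+\xi_0u)\cdot(q+x)}\Big|\lesssim\Big(\frac{\Re\eta}{|\eta|}\Big)^{n/2}.
\]
\end{proposition}

\begin{proof}
Let $\varrho=1+\alpha^2/4$, $\alpha'=\alpha/\varrho$, and
\[
U_1=\varrho\big(\xi_1(p-w_1)+\xi_0(u-w_3)\big),\qquad U_2=(q-w_2)+(x-w_4).
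\]
After absorbing factors of modulus $1$ into $f_1$ and $f_2$, the phase is $e^{2\pi iU_1\cdot U_2/\varrho}$. For $z\in\R^n$ put $\Phi_U(z)=g_\alpha(z)e^{2\pi iU\cdot z}$ and $\Psi_U(z)=g_{4/\alpha}(z-U)$. Completing the square gives
\begin{gather*}
\int\Phi_{U_1}\Psi_{U_2}=g_{\alpha'}(U_1)g_{\alpha'}(U_2)\,e^{2\pi iU_1\cdot U_2/\varrho},\\
\int\Phi_U\overline{\Phi_{U'}}=\int\Psi_U\Psi_{U'}=e^{-\pi|U-U'|^2/\alpha}.
\end{gather*}
So the quantity to be bounded is $|\iint\hat\gamma_\eta(w)\,\E G_1G_2\,dw\,dz|$, where
\[
G_1=\sum_{p,u}\frac{f_1(p,u)}{g_{\alpha'}(U_1)}\Phi_{U_1}(z)e^{2\pi iw\cdot p},\qquad G_2=\sum_{q,x}\frac{f_2(q,x)}{g_{\alpha'}(U_2)}\Psi_{U_2}(z)e^{-2\pi iw\cdot q}.
\]
We have $|\hat\gamma_\eta|=(\Re\eta/|\eta|)^{n/2}\hat\gamma_y$ with $y=|\eta|^2/\Re\eta\leq1$. By Cauchy--Schwarz it therefore suffices to show that $N_j=\iint\hat\gamma_y(w)\,\E|G_j|^2\,dw\,dz\lesssim1$ for $j=1,2$.

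Let $h(p,u)=g_\beta(p-w_1)\gamma_\alpha(u-w_3)/g_{\alpha'}(U_1)$, and let $U_1'$ be the value of $U_1$ at $(p',u')$. Since $m_4\geq0$,
\begin{align*}
N_1&\leq\E\sum_{p,u,p',u'}h(p,u)h(p',u')\,e^{-\pi|U_1-U_1'|^2/\alpha}\,\gamma_y(p-p')\\
&\lesssim\E\sum_{p,u,u'}h(p,u)h(p,u')\,e^{-\pi\varrho^2\xi_0^2|u-u'|^2/\alpha}\lesssim\E\sum_{p,u}h(p,u)^2.
\end{align*}
The second and third steps both apply \eqref{eq:local} to a measure of the form \eqref{eq:pair}. The second uses the kernel $h(p,u)h(p',u')e^{-\pi|U_1-U_1'|^2/\alpha}$, the difference $p-p'$, and $y\leq1$. The third uses the kernel $h(p,u)h(p',u')\chi(p-p')$, the difference $u-u'$, and $\varrho^2\xi_0^2/\alpha\geq1$.

The function $h^2$ is a Gaussian with maximum $(\alpha\beta\varrho)^{n/2}$ and matrix
\[
M=\begin{pmatrix}\beta-\alpha\varrho\xi_1^2&-\alpha\varrho\xi_0\xi_1\\-\alpha\varrho\xi_0\xi_1&2\alpha-\alpha\varrho\xi_0^2\end{pmatrix}.
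\]
This matrix is positive definite for large $n$, tends to $0$, and has determinant $(1+o(1))\alpha\beta$. Lemma~\ref{lem:wide} gives $N_1\lesssim\int h^2=(\alpha\beta\varrho/\det M)^{n/2}\lesssim1$. The proof for $N_2$ is the same, with $\xi_0$ and $\xi_1$ replaced by $1/\varrho$.
\end{proof}

\section{Asymptotic analysis of the third level}\label{sec:third}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By scaling we may take $r=\sqrt n/(2\pi)$, for which $\vol(B_r)\leq(e/(2\pi))^{n/2}$. Suppose the theorem is false. Then for an infinite set of dimensions there are a nonempty compact $V$ and a pseudo-packing $\E$ of level $3$ on $V$ with
\[
N:=\E\sum_p1\gtrsim\vol(V+B_{\sqrt n}).
\]

We first move a point to the origin. For $j\leq4$ define
\[
\E_0\sum_{x_1,\dots,x_j}f(x_1,\dots,x_j)=\frac1N\,\E\sum_{u,x_1,\dots,x_j}f(x_1-u,\dots,x_j-u).
\]
This is a pseudo-packing of level $2$. Properties (a) and (b) are inherited. For (c), let $G$ have degree at most $2$ and let $G_u$ be its translate by $u$. Then
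\[
N\,\E_0|G|^2=\E\sum_{u,u'}\chi(u-u')G_u\overline{G_{u'}}=\int\E\Big|\sum_u\psi(u-w)G_u\Big|^2dw\geq0.
\]
We now apply Proposition~\ref{prop:osc} three times.

\emph{Two points.} Let $\int h\,d\sigma=N^{-1}\E\sum_{p,q}h(p-q)=\E_0\sum_ph(p)$. This measure is admissible and nonnegative, with $\sigma(0)=1$. At least half of the mass of $\gamma_1$ lies in $B_{\sqrt n}$, so Cauchy--Schwarz gives
\[
N\int\gamma_{1/2}\,d\sigma=\int\E\Big(\sum_p\gamma_1(w-p)\Big)^2dw\geq\frac{(N/2)^2}{\vol(V+B_{\sqrt n})}\gtrsim N.
\]
Hence there are $\zeta_0=y_0+i\xi_0\to i$ with
\begin{equation}\label{eq:two}
\Big|\E_0\sum_p\gamma_{\zeta_0}(p)\Big|\gtrsim1.
\end{equation}

For the next two steps, note that Lemma~\ref{lem:mean} makes Proposition~\ref{prop:osc} applicable to $\sigma_a$ and $\sigma_{a^+}$, formed with $\E_0$, whenever the weight $a$ satisfies
\begin{equation}\label{eq:weight}
\Big|\E_0\sum_pg_{y_0}(p)a(p)\Big|\gtrsim1\qquad\text{and}\qquad\E_0\sum_pa^+(p)^2\lesssim1.
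\end{equation}

\emph{Three points.} The weight $a_0(p)=g_{y_0}(p)e^{-\pi i\xi_0|p|^2}$ satisfies \eqref{eq:weight}, by \eqref{eq:two} and Lemma~\ref{lem:wide}. Hence there are $\zeta_1=y_1+i\xi_1\to i$ with
\begin{equation}\label{eq:three}
\Big|\E_0\sum_{x,p}a_0(x)\overline{a_0(p)}\,\gamma_{\zeta_1}(x-p)\Big|\gtrsim1.
\end{equation}

\emph{Five points.} Let
\[
a_1(p)=e^{\pi i\xi_0|p|^2}\sum_xa_0(x)\gamma_{\zeta_1}(x-p).
\]
The first condition in \eqref{eq:weight} is exactly \eqref{eq:three}. The second holds because Lemma~\ref{lem:wide} gives $\E_0\sum_pa_1^+(p)^2\lesssim\|g_{y_0}*\gamma_{y_1}\|_2^2\leq1$. This time we take $\tau_0=1$. We obtain $\zeta\to(1+i)\tanh(\pi/2)$ such that
\begin{equation}\label{eq:five}
T=\E_0\sum_{p,q}a_1(p)\overline{a_1(q)}\,\gamma_\zeta(p-q)\qquad\text{satisfies}\qquad|T|\gtrsim1.
\end{equation}

\emph{Changing the origin.} In terms of $\E$, the quantity $NT$ is a sum of a translation invariant function of five points. These are the origin $u$, the points $p$ and $q$, and the summation variables $x$ and $x'$ of $a_1(p)$ and $a_1(q)$. Since $m_5$ is symmetric, we may take $x'$ as the origin instead:
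\[
T=\E_0\sum_{p,u,q,x}a_0(x-u)\overline{a_0(u)}\,e^{\pi i\xi_0(|p-u|^2-|q-u|^2)}\,\gamma_{\zeta_1}(x-p)\overline{\gamma_{\zeta_1}(q)}\,\gamma_\zeta(p-q).
\]
Put $\alpha=2(y_0+y_1)$, $\delta=\sqrt\alpha$, $\beta=4\delta+2\alpha$, and $\eta=\zeta-i\xi_1-\delta$. Then
\[
\gamma_\zeta(v)=C\gamma_\eta(v)e^{-\pi(\delta+i\xi_1)|v|^2},\qquad C=(\Re\zeta/\Re\eta)^{n/2}\lesssim1.
\]
Apart from $\gamma_\eta(p-q)$, the phases linking $\{p,u\}$ with $\{q,x\}$ are
\[
e^{-\pi i\xi_0|x-u|^2},\quad e^{-\pi i\xi_0|q-u|^2},\quad e^{-\pi i\xi_1|x-p|^2},\quad e^{-\pi i\xi_1|q-p|^2}.
\]
Expanding the squares, we find continuous functions $\omega_1,\omega_2$ of modulus $1$ with
\[
T=C\,\E_0\sum_{p,u,q,x}\Gamma\,\omega_1(p,u)\,\omega_2(q,x)\,\gamma_\eta(p-q)\,e^{2\pi i(\xi_1p+\xi_0u)\cdot(q+x)},
\]
where
\[
\Gamma=e^{-\pi\delta|p-q|^2}g_{y_0}(x-u)\,g_{y_0}(u)\,\gamma_{y_1}(x-p)\,\gamma_{y_1}(q).
\]
Integrating over $u,x,p,q$ in this order gives $\int\Gamma\leq\delta^{-n/2}$. In the variables $(p,q,u,x)$, the matrix of $\Gamma$ is at most $\operatorname{diag}(\beta/2,\beta/2,\alpha,\alpha)$. Also $\gamma_{\beta/2}=(\beta/4)^{n/4}g_\beta$. So by \eqref{eq:mixture}, $\Gamma$ is an integral of the functions
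\[
g_\beta(p-w_1)\,g_\beta(q-w_2)\,\gamma_\alpha(u-w_3)\,\gamma_\alpha(x-w_4)
\]
against a nonnegative measure of mass at most $(\beta/(4\delta))^{n/2}\lesssim1$.

Finally, $\eta\to b-i(1-b)$, where $b=\tanh(\pi/2)\in(1/2,1)$. Since $b^2+(1-b)^2<b$, Proposition~\ref{prop:cycle} applies for large $n$ and gives
\[
|T|\lesssim\Big(\frac{b^2}{b^2+(1-b)^2}\Big)^{n/4}.
\]
This is exponentially small, contradicting \eqref{eq:five}.
\end{proof}

\section{The $k$-point bounds}\label{sec:kpoint}

Fix $s_0\in(0,2/\pi)$ and let $B$ be the ball $\{s<s_0\}$ in $\R^n$. The proof of the next lemma follows the Mellin transform argument of \cite{OAI}.

\begin{lemma}\label{lem:mass}
There is a $\kappa>0$ such that for large $n$, every radial Schwartz function $f$ satisfies $\int_B|f|\leq e^{-\kappa n}(\|f\|_1+\|\hat f\|_1)$.
\end{lemma}

\begin{proof}
Assume $\|f\|_1+\|\hat f\|_1=1$. Put $m=n/2$ and $M_f(z)=\int f\,s^{m(z-1)}\,dv$. Then $|M_f|,|M_{\hat f}|\leq1$ on the line $x=1$. By Stirling's formula, Euler's gamma function satisfies $\Gamma(1+w)=(w/e)^wS(w)$ with $|S(w)|\asymp(1+|w|)^{1/2}$ for $\Re w\geq0$. The formula for the Fourier transform of a power of $|v|$ becomes
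\[
zM_f(z)=(1-z)M_{\hat f}(1-z)\,\frac{(z/e)^{mz}}{((1-z)/e)^{m(1-z)}}\,\frac{S(mz)}{S(m(1-z))}.
\]
Let $\Lambda(z)=\int_1^z\log Q$, which is continuous on $\mathcal S$. Its real part vanishes on the line $x=1$, where $Q=1/Y>0$. Since $Q(z)Q(1-z)=z(1-z)$, the first fraction above equals $e^{m(\Lambda(z)-\Lambda(1-z))}$. Hence $z(1+z)^{-1}M_f(z)e^{-m\Lambda(z)}$ is bounded by an absolute constant on both edges of $\mathcal S$. For fixed $n$ it grows at most like $e^{O(|\tau|\log|\tau|)}$, so by the Phragm\'en--Lindel\"of principle the bound holds on all of $\mathcal S$.

Fix $x\in(0,1)$ with $Q(x)>s_0$. We have $\Re\Lambda(x+i\tau)=-\int_x^1\log|Q(u+i\tau)|\,du$. Here $|Q(u+i\tau)|\geq Q(x)$ by Lemma~\ref{lem:D0}, and $|Q|\sim|\tau|$. Therefore $\int|M_f(x+i\tau)|\,d\tau=O(Q(x)^{-m(1-x)})$, and Mellin inversion gives
\[
\int_B|f|\leq\frac{s_0^{m(1-x)}}{2\pi(1-x)}\int_\R|M_f(x+i\tau)|\,d\tau=O\big((s_0/Q(x))^{m(1-x)}\big).\qedhere
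\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kpoint}]
Scale so that $B$ has radius $2r$, and let $\epsilon=2e^{-\kappa n}$. By Lemma~\ref{lem:mass} and averaging over rotations, every real even Schwartz function $f$ satisfies
\[
\Big|\int_Bf\Big|\leq\epsilon\Big(\int_{\R^n\setminus B}|f|+\|\hat f\|_1\Big).
\]
The Hahn--Banach theorem now gives an even real function $h$, with $h=-1$ on $B$ and $|h|\leq\epsilon$ elsewhere, such that $|\int fh|\leq\epsilon\|\hat f\|_1$ for all these $f$. Taking $f$ to be an autocorrelation and approximating, we get
\begin{equation}\label{eq:opnorm}
\Big|\iint\phi(p)\phi(q)h(p-q)\,dp\,dq\Big|\leq\epsilon\|\phi\|_2^2
\end{equation}
for all real $\phi\in L^1\cap L^2$.

On sets of size $j\leq k$, let $\lambda$ be the image of the measure on $V^j$ with density $\rho_j/j!$, where
\[
\rho_j(u_1,\dots,u_j)=\prod_{i<i'}\big(1+h(u_i-u_{i'})\big).
\]
This defines a nonnegative measure on $\mathcal I_k$ with objective value $\vol(V)$. To check \eqref{eq:kpoint}, we may split the sum according to which $u_i$ coincide, and so assume they are distinct. We may also assume that $G_u=a+\sum_{p\notin\{u_1,\dots,u_j\}}\phi(p)$, with $a$ and $\phi$ real and depending on $u$. Let $w(p)=\prod_i(1+h(p-u_i))$. The left hand side of \eqref{eq:kpoint} is then the integral against $\rho_j(u)\,du$ of
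\[
\Big(a+\int_V\phi w\Big)^2+\int_V\phi^2w+\iint_{V\times V}(\phi w)(p)\,(\phi w)(q)\,h(p-q)\,dp\,dq.
\]
For large $n$ we have $0\leq w\leq(1+\epsilon)^k\leq2\leq1/\epsilon$, so this is nonnegative by \eqref{eq:opnorm}. Hence $\Delta_k(V,r)\geq\vol(V)$. Since $\vol(B_r)^{1/n}\to\frac12\sqrt{es_0}$, the theorem follows by letting $s_0\to2/\pi$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:codes}]
Theorem~\ref{thm:main} gives
\[
\las_3(S^{n-1},r)\leq e^{-cn}(1+2\pi r)^n(e/(2\pi))^{n/2}r^{-n}.
\]
Lifting the unit ball of $\R^{n-1}$ to the upper hemisphere does not decrease distances, so it takes feasible measures to feasible measures. For fixed $r$, Theorem~\ref{thm:kpoint} thus gives $\Delta_k(S^{n-1},r)\gtrsim(e/(2\pi))^{n/2}r^{-n}$. It remains to choose $\theta_0$ small enough that $2\pi\sin(\theta_0/2)\leq c/3$.
\end{proof}

\end{document}
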